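# Spontaneous order in the majority-vote model on triangular and Kagomé lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The order/disorder transition of the majority-vote model on the triangular and Kagomé lattices has been observed in Monte Carlo simulations. We prove that it exists. For all sufficiently small noise $q$ the model has two stationary states of opposite magnetization, so that $0<q_c\le1/3$ (triangular) and $0<q_c\le1/4$ (Kagomé). In these states correlations decay faster than any power. A flat interface between them has Gaussian fluctuations with growth exponent exactly $1/4$. The proof is an induction on scales for the motion of the interface and does not use detailed balance. The honeycomb lattice and the exponents at $q_c$ are not covered.

**Keywords:** majority-vote model, phase transition, non-equilibrium, renormalization

## I. Introduction

The majority-vote model (MVM) [1] is an irreversible spin system with up-down symmetry. According to the hypothesis of Grinstein *et al.* [2], such a system should behave on large scales like the equilibrium Ising model.

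Lima and Malarz [3] simulated the MVM on two Archimedean lattices. Santos *et al.* [4] found an order/disorder transition on the triangular, honeycomb and Kagomé lattices, and reported non-Ising exponents. Acuña-Lara *et al.* [5] obtained Ising exponents on the first two of these. Yu [6] obtained them on all eleven Archimedean lattices, together with precise values of $q_c$. All these results are numerical.

The published rigorous results concern other settings. Gray [7] proved ergodicity in one dimension. Bramson and Gray [8] and Ding and Huang [9] proved non-ergodicity on trees. Chen and Balister *et al.* [10] treated a fixed torus with vanishing noise. Toom's theorem [11] and its extensions [12] give order for rules that erode droplets at a positive speed. In the isotropic MVM, symmetry prevents a flat interface from moving on average, so this mechanism is absent. The Peierls argument is also unavailable, because the stationary measure is unknown.

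Our goal is to prove the existence of the transition observed in Ref. [4]. We do so for the triangular $(3^6)$ and Kagomé $(3,6,3,6)$ lattices, by showing that an interface follows the stochastic heat equation on every large scale, so that droplets shrink by curvature.

Several ideas come from earlier work. Induction with a scale-dependent diffusion constant was developed for random walks in random environments [13]. The elimination of sparse droplets scale by scale appears in Refs. [14]. The description of a noiseless Ising interface by an exclusion process is classical [15], and coalescence through an area martingale follows Wilson [16]. On the Kagomé lattice the noiseless interface is not a simple exclusion process. We represent it as an exclusion process whose bonds open and close autonomously.

## II. Model and method

### A. The model

We draw the triangular lattice as $\{(x,y)\in\mathbb Z^2:x+y\text{ even}\}$, with bonds $(\pm1,\pm1)$ and $(0,\pm2)$. Deleting the sites with $x$ even and $y\equiv x \pmod 4$ gives the Kagomé lattice. Both are invariant under translations by $4\mathbb Z^2$ and reflections in the axes. A *column* is the set of sites with a given $x$.

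The spin $\sigma_i=\pm1$ flips at rate
$$w_i=\tfrac12\Big[1-(1-2q)\,\sigma_i\,\mathrm{sign}\Big(\sum_{j\sim i}\sigma_j\Big)\Big],\qquad 0\le q\le\tfrac12, \tag{1}$$
where $\mathrm{sign}\,0=0$. The sum has $z=6$ or $z=4$ terms.

Give each site a rate-one Poisson clock with independent marks $U$, uniform on $[0,1]$. At a ring the spin becomes $+$ if $2U<1+(1-2q)\,\mathrm{sign}(\sum_j\sigma_j)$, and $-$ otherwise. This coupling of all initial states is monotone. It also has *finite speed*: in time $t$, influence travels farther than $Ct+d$ with probability at most $Ce^{-d}$ [17].

Let $\pi^\pm_{s,t}$ be the configuration at time $t$ started from all $\pm$ at time $s$. We call these the *backgrounds*. They are monotone in $s$, so their laws converge to stationary measures with magnetizations $\pm M(q)$. Put
$$q_c=\sup\{q:M(q)>0\},\qquad \omega(t)=\sup_i\mathbb P\big(\pi^+_{0,t}(i)\ne\pi^+_{-1,t}(i)\big).$$
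Then
$$M(q)\ge1-2\sum_{t=0}^\infty\omega(t). \tag{2}$$

### B. Interfaces and scales

A trajectory is *between* functions $v$ and $u$ at time $t$ if it agrees with $\pi^+_{0,t}$ where $y>u(x)$ and with $\pi^-_{0,t}$ where $y<v(x)$. The configuration $\langle f\rangle$ is minus exactly where $y<f(x)$. The *height* $h_t(x)$ is the ordinate of the highest site of column $x$ at which $\sigma_t\neq\pi^+_{0,t}$. It increases when minus spins are added. We extend it to real $x$ as a step function.

Fix
$$A=1000,\quad \kappa=10^{-6},\quad \eta=10^{-9},\quad \varepsilon=10^{-12},\quad \alpha=\tfrac12+30\varepsilon .$$
The *scales* are $\ell_{k+1}=\lfloor\ell_k^\eta\rfloor\ell_k$, with $\ell_0$ large. Consecutive scales are written $\ell$ and $L=b\ell$. We put $n=b^2$, $\lambda=\lambda_\ell=\ell\log^3\ell$ and $\Lambda=\lambda_L$. The notation $\rho\approx a$ means that $\rho$ is the first scale not below $a$.

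The symbol $\lesssim$ hides constants and powers of the logarithm of the current scale. "W.o.p." (with overwhelming probability) means that the failure probability is smaller than every negative power of that scale.

Statements at scale $\ell$ refer to a box of side $\ell^4$ centred on the interface, and heights are truncated to this box. By finite speed, data outside a slightly larger box can be extended in any convenient way. A statement at a smaller scale is applied throughout the box by a union bound.

Let $F_\ell^\theta$ be the class of functions with
$$|f(x)-f(x')|\le(1+\theta)\,|x-x'|^\alpha/\log\ell\qquad\text{for }|x-x'|\le\ell,$$
and let $F_\ell=F_\ell^0$. Note that $F_L^{3\eta/4}\subset F_\ell$. An initial configuration is *$\ell$-admissible*, with *profile* $f\in F_\ell$, if it is between $f\pm\ell^{1/10}$. Fluctuations are measured by
$$\|N\|_{r,\ell}=\frac{\sup|N|}{\ell^{1/2}}+\sup_{x,x'}\frac{|N(x)-N(x')|}{(|x-x'|+r^{1/7})^{1/2}},\qquad \|N\|_\ell=\|N\|_{\ell,\ell}.$$

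Averaging $N$ over intervals of length $r^{1/7}$ gives the following *smoothing rule*. Suppose $f\in F_\rho^\theta$, and the second supremum, restricted to $|x-x'|\le\rho$, is at most $r^{4\varepsilon}$. Then $f+N$ is within $r^{1/13}$ of a function in $F_\rho^{\theta+o(1)}$. Indeed, the average has $\alpha$-Hölder constant $O(r^{4\varepsilon-30\varepsilon/7})$.

### C. The induction hypothesis

Each scale carries a diffusion constant $D_\ell$ and a noise strength $s_\ell$. Write $P_t=\exp(tD_\ell\partial_x^2)$ and $P=P_{\ell^2}$. The hypothesis at scale $\ell$ consists of seven statements.

**(B) Bulk.** $\omega(t)\le(t+10)^{-10^7}$ for $t\le\ell^3$.

**(R) Regularity.** Start from an admissible configuration with profile $f$. With probability at least $1-\ell^{-A}$, for all $t\in[\ell^{1/2},\ell^2]$, the trajectory is between $h_t\pm\ell^{1/12}$ and $\|h_t-P_tf\|_\ell\le\ell^\varepsilon$.

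**(L) Locality.** Let two admissible configurations agree on the columns of an interval $I$ and use the same clocks there. Outside $I$ their clocks are either the same or independent. With probability at least $1-\ell^{-A/2}$, they agree until time $\ell^2$ on $I$ shortened by $\lambda$ at each end.

**(C) Coalescence.** Let $v\le u$ in $F_\ell$ satisfy $\int_{-3\lambda}^{3\lambda}(u-v)\le\ell^{3/2-\kappa}$. With probability at least $1-\ell^{-\kappa/10}$, the trajectories from $\langle u\rangle$ and $\langle v\rangle$ agree on $[-\lambda,\lambda]$ at time $\ell^2$.

**(T) Thinning.** Let $v\le u$ in $F_\ell$ satisfy $u-v\le\ell^{1/2-2\kappa}$ on $[-\lambda,\lambda]$ and $u-v\le\ell^{1/2+2\varepsilon}$ on $[-20\lambda,20\lambda]$. Start from *any* configuration between $v$ and $u$. With probability at least $1-\ell^{-A/3}$, at time $\ell^2$ and on $[-10\lambda,10\lambda]$, it is between $h\pm\ell^{1/12}$ and $\|h-Pu\|_\ell\le\ell^{3\varepsilon}$.

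**(M) Mean.** Starting from $\langle f\rangle$ with $f\in F_\ell$, we have $|\mathbb Eh_{\ell^2}(x)-Pf(x)|\le\ell^{2/5}$.

**(V) Variance.** For the same initial state,
$$\Big|\ell^{-2}\sum_{|y-x|\le3\lambda}\mathrm{Cov}\big(h_{\ell^2}(x),h_{\ell^2}(y)\big)-s_\ell\Big|\le\ell^{-1/20}.$$

An admissible configuration lies between $\langle f\pm\ell^{1/10}\rangle$, and the mean heights of these two differ by $O(\ell^{1/10})$. Thus (M) and (V) extend to admissible configurations with negligible additional errors.

## III. Results and Discussion

**Theorem.** *On the triangular and Kagomé lattices there is $q_0>0$ such that, for $0<q<q_0$:*

*(a) $M(q)>0$, and $M(q)\to1$ as $q\to0$.*

*(b) Local observables relax from the all-plus or all-minus state faster than any power of time. In the two limit states, connected correlations decay faster than any power of distance.*

*(c) Starting from $\langle0\rangle$, $t^{-1/4}h_t(0)$ converges in law to a centred, non-degenerate Gaussian.*

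*For $q>1/2-1/z$ the stationary state is unique. Hence $0<q_c\le1/2-1/z$.*

The Theorem follows from two propositions.

**Proposition 1.** *Let $L$ be large. Suppose the hypothesis holds at all scales $\rho\in[L^{1/60},\ell]$, with $D_\rho,s_\rho$ in a fixed compact subset of $(0,\infty)$ and $|D_{\rho'}-D_\rho|\le\rho^{-1/20}$ for $\rho'\ge\rho$. Then it holds at scale $L$, with $|D_L-D_\ell|\lesssim\ell^{-1/10}$ and $|s_L-s_\ell|\lesssim\ell^{-1/20}$.*

**Proposition 2.** *At $q=0$ the hypothesis holds for all large real $\ell$, with fixed constants $D_*,s_*>0$. It holds with half the allowed failure probabilities and half the allowed errors in (M) and (V).*

Parts A–F prove Proposition 1 and Part G proves Proposition 2.

### A. Fluctuation estimates

For $f\in F_\rho^\theta$ and $t\le\rho^2$, changing the diffusion constant by $\delta$ changes $P_tf$ by $O(\delta\rho^{30\varepsilon})$ in the norms $\|\cdot\|_{r,\rho}$. This is $o(1)$ whenever we pass between the constants of different scales. It matters only in Part F.

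*Restarting.* Let $\mu=\lfloor L^{1/2000}\rfloor$. A *bulk fault* occurs at site $i$ and time $j\mu$ if, for either sign,
$$\pi^\pm_{(j-2)\mu,\,j\mu}(i)\ne\pi^\pm_{(j-1)\mu,\,j\mu}(i).$$
By (B) this has probability at most $L^{-4990}$. Except with probability $L^{-4A}$, there is no bulk fault in the box before time $L^2$. We assume this everywhere except in Part B.

Without bulk faults, $\pi^\pm_{s,t}$ does not depend on $s\le t-2\mu$. Consider a trajectory between $v$ and $u$ at time $s$. Set its spins to $+$ above $u+C\mu$ and to $-$ below $v-C\mu$, and start new backgrounds. By monotonicity and finite speed, this changes neither the trajectory nor its height after time $s+2\mu$. We always restart in this way before applying the hypothesis at a later time.

By (B), $\pi^+\ne\pi^-$ at a given site with probability at least $1/2$. Up to the finite-speed error, sites $C\mu$ apart are independent. So w.o.p. every vertical segment of length $\mu^2$ contains such a site, and a trajectory between $v$ and $u$ has $v-\mu^2\le h\le u$.

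**Lemma 1.** *Let $\rho\in[L^{1/60},\ell]$ be a scale, $k\le\rho^{2\eta}$ and $a\ge1$. Let $\xi_1,\dots,\xi_k$ be adapted random functions with $\|\xi_i\|_{r,\rho}\le a$. Given the past, suppose that $|\mathbb E\xi_i(x)|\lesssim\rho^{2/5}$, and that $|\mathrm{Cov}(\xi_i(x),\xi_i(x'))|\le1$ for $|x-x'|>3\lambda_\rho$. Then w.o.p. $N=\sum_iP_{(k-i)\rho^2}\xi_i$ satisfies $\|N\|_{r,\rho\sqrt k}\lesssim a$.*

*Proof.* The term $i=k$ is bounded by assumption. For $j\ge1$ and $d=|x-x'|$, the kernel $p_j$ of $P_{j\rho^2}$ obeys
$$\sum_yp_j(y)^2\le\frac{C}{\rho\sqrt j},\qquad\sum_y[p_j(x-y)-p_j(x'-y)]^2\le\frac{C\min(1,d^2/j\rho^2)}{\rho\sqrt j}.$$
The conditional means contribute $o(1)$ to the norm. The remaining martingale for $N(x)$ has increments $\lesssim a\sqrt\rho$ and predictable variance $\lesssim a^2\rho\sqrt k$. For $N(x)-N(x')$ these bounds are $a\sqrt d$ and $a^2d$. Freedman's inequality [18] bounds the probability of a deviation $u$ by $2\exp[-u^2/(2V+2cu/3)]$, for increments at most $c$ and variance at most $V$. A union bound finishes the proof. ∎

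We apply Lemma 1 to increments $\xi=h_{t+\rho^2}-P_{\rho^2}h_t$ of $\rho$-admissible trajectories. The condition on the mean is (M). By (L), a height is a function of the clocks within distance $\lambda_\rho$, up to probability $O(\rho^{-A/2})$. This gives the condition on covariances.

We replace $\xi$ by zero if admissibility or the norm bound fails. From an admissible state the norm bound fails with probability $O(L^{-10})$, and w.o.p. $|\xi|\le C\rho^2$, so the two conditions survive. Induction on the steps then shows that no replacement is made on the events under consideration.

**Lemma 2.** *Let $L^{1/60}\le r<\rho\le L$ be scales. Start between $f\pm r^{1/10}$ with $f\in F_\rho^{\eta/2}$, and restart at the multiples of $r^2$. Call a step faulty if the conclusion of (R) at scale $r$ fails somewhere in the box. A faulty step occurs before time $\rho^2$ with probability at most $L^{-10}$. W.o.p., at all restart times $t\le\rho^2$ preceding the first faulty step,*
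$$\|h_t-P_tf\|_{r,\rho}\lesssim r^\varepsilon .$$

*Proof.* Use induction on $\rho$, and let $\rho'$ be the preceding scale. Increments over times $\rho'^2$ have norm $\|\cdot\|_{r,\rho'}\lesssim r^\varepsilon$, by the induction assumption or, if $\rho'=r$, by (R). Lemma 1 bounds their sums. By the smoothing rule, the state after each increment is again between $g\pm r^{1/10}$ with $g\in F_{\rho'}$, so the argument continues. The induction assumption also bounds a final incomplete increment.

The number of scales between $r$ and $L$ is bounded, so only a power of the logarithm is lost. The probability of a fault is at most $CL^6r^{-A}$, up to the w.o.p. error. ∎

**Corollary.** *Let $L^{1/10}\le\rho\le L^{1/4}$ and $f\in F_\rho$. Any trajectory starting between $f\pm w$ stays between $P_tf\pm(w+\rho^{1/2+\varepsilon})$ until time $\rho^2$, except with probability $L^{-3A}$.*

*Proof.* Apply Lemma 2 to $\langle f+w\rangle$ with $r\approx\rho^{1/5}$. After a faulty step, start again from $\langle g+Cr^2\rangle$, where $g$ is the last profile. By finite speed this is still an upper bound. More than $A$ faults have probability at most $L^{-10A}$. Each stretch between faults adds $\lesssim r^\varepsilon\sqrt\rho+r^2$. The lower bound is symmetric. ∎

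### B. Elimination of droplets: statement (B)

By finite speed we may work on a torus of side about $L^4$ until time $L^3$. Put $\sigma_t=\pi^+_{-\mu,t}$, and put $\zeta_t=\pi^+_{(j-1)\mu,t}$ for $j\mu\le t<(j+1)\mu$. Call $\{\sigma_t\ne\zeta_t\}$ the *damage*. It is created only at bulk faults. If it is empty at some time $t\ge\mu$, monotonicity gives $\pi^+_{-1,\cdot}=\pi^+_{0,\cdot}$ from then on.

Fix $p$. Bulk faults more than $C\mu$ apart are independent up to the finite-speed error. Except with probability $L^{-p}$, they are therefore covered by $K=K(p)$ space-time boxes of side $C\mu$.

Put $X=L/\log L$ and $Y=L^{1/2+2\varepsilon}$. We proceed in rounds of duration at most $O(L^2)$. At the start of a round the damage is covered by $O(K)$ translates of $[-\theta X,\theta X]\times[-\theta Y,\theta Y]$, with $\theta$ bounded. By merging rectangles and multiplying $\theta$ by a bounded factor, we make their fivefold dilates disjoint.

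Consider one rectangle, centred at the origin. It lies below the wedge
$$f(x)=2\theta Y-|x|\,Y/X,$$
which belongs to $F_L$. We have $P_tf\le f$ for all $t$, and $P_{L^2}f\le-\theta Y$.

Compare with the configuration equal to $\zeta$ above $f$ and to $-1$ below it. After time $2\mu$ we restart it and apply Lemma 2 with $\rho=L$ and $r\approx L^{1/5}$. Its fluctuations are $o(Y)$. Do the same for the wedge reflected in the $x$ axis.

Until a fault of either kind occurs, the damage from this rectangle stays in its threefold dilate. At the end of the round it lies both in $\{y<0\}$ and in $\{y>0\}$, so it is empty. Different rectangles do not interact, since their damage sets never become adjacent.

A fault ends the round. The damage is then in the fourfold dilates or within $O(r^2)$ of the new bulk faults, and we begin another round. Only $O(K)$ rounds end in a bulk fault. Each round contains a faulty step with conditional probability $O(L^{-10})$. Hence, except with probability $O(L^{-p})$, the damage disappears within a bounded number of rounds. This gives
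$$\omega(t)\le C_pL^{-p}\qquad(\ell^3\le t\le L^3) \tag{3}$$
for every fixed $p$. The choice $p=4\cdot10^7$ proves (B).

### C. Regularity: statement (R)

We prove (R) for the larger class $f\in F_L^{\eta/4}$.

Suppose a state is between $g\pm w$, with $g\in F_\rho$ and $2w\le\rho^{1/2-2\kappa}$. A *repair from scale $\rho$* runs it for time $\rho^2$ and applies (T) throughout the box. On success it is between $h\pm\rho^{1/12}$, with $\|h-P_{\rho^2}g\|_\rho\lesssim\rho^{3\varepsilon}$. On failure the Corollary places it between $P_{\rho^2}g\pm2\rho^{1/2+\varepsilon}$. We can then try again at the scale $\approx\rho^{1+5\kappa}$, and so on until success.

First repair from the scale $\approx L^{0.21}$, and then from $r\approx L^{1/10}$. Next apply Lemma 2 with this $r$ and $\rho=L$. After each faulty step, use the Corollary, repair from the scale $\approx r^{1+5\kappa}$, and apply Lemma 2 again.

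Each failure or fault has conditional probability at most $L^{-10}$, so we may assume that there are at most $A$ of them. Since $(1+6\kappa)^{A+1}<1.05$, the first repair uses scales below $L^{0.23}$ and the others use scales below $r^{1.05}$. Consequently:

- The first two repairs end before time $L^{1/2}$.
- Every repair after the first ends with a thickness $O(r^{1.05/12})$, below the $r^{1/10}$ required by Lemma 2.
- During later repairs, and between restart times, the state is within $L^{0.06}$ of its last profile.

Thus $h_t-P_tf$ is a bounded sum of terms of norm $\|\cdot\|_L\lesssim L^{0.7\varepsilon}$, plus $O(L^{0.06})$. As $0.06<1/14$, this proves (R). By the smoothing rule all profiles used lie in $F_L^{\eta/2}$, as required.

In particular, on the event in (R) the state is $\rho$-admissible at all times in $[L^{1/2},L^2]$, for every scale $\rho\in[L^{0.9},\ell]$. In Parts D and F we stop the trajectories if this fails.

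### D. Locality and coalescence

*Statement (L).* We again allow profiles in $F_L^{\eta/4}$. Before time $L^{1/2}$, disagreement moves by $O(L^{1/2})$. Suppose that at a later stopping time the trajectories agree on $I'\subset I$. We claim that disagreement advances by $2L\log L$ into $I'$ before time $L^2$ with conditional probability at most $1/2$.

Use steps of duration $\ell^2$. At each step both states lie between $\langle v\rangle$ and $\langle u\rangle$, where $v$ and $u$ are the minimum and maximum of the two profiles, shifted by $\ell^{1/10}$. By (L), these bounds evolve identically under both sets of clocks, away from the ends of $I$. There (M) gives
$$\mathbb E\big(|h-h'|_{k+1}\mid\text{past}\big)\le P|h-h'|_k+C\ell^{2/5}.$$
Hence $\mathbb E|h-h'|\le Cn\ell^{2/5}$ at distance $L\log L$ from the ends of $I'$.

Fix an interval of length $4\lambda$ at each of these two places. By Markov's inequality and (C), the trajectories agree on both intervals after every step, except with probability $O(n\ell^{-\kappa/10})$. By (L) they then agree on the two middle columns at all times, which shields the columns in between. This proves the claim.

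To advance by $\Lambda$, disagreement must make at least $\frac13\log^2L$ such advances. By the strong Markov property this does not happen w.o.p. The remaining failure probability, from (R), is $O(L^{-A})$.

*Statement (C).* The area bound and Hölder continuity give $u-v\le L^{1/2-\kappa/4}$ on $[-3\Lambda,3\Lambda]$. Multiply $u-v$ by a smooth cutoff equal to one on $[-2\Lambda,2\Lambda]$ and to zero outside $[-3\Lambda,3\Lambda]$. The new $u$ lies in $F_L^{\eta/4}$. By (L) at scale $L$ it suffices to treat this pair, and its disagreement stays in $[-4\Lambda,4\Lambda]$.

Use steps of duration $\rho^2$, where $\rho\approx\ell^{1-3\kappa}$, and put
$$Y_k=\sum_{|x|\le5\Lambda}\big(h^u_k(x)-h^v_k(x)\big)\ge0 .$$
By (M), $Y$ is a martingale up to a total drift $L^{1.41}$. Its increments are $\lesssim L\rho^{1/2+\varepsilon}$. We claim that
$$Y_k>\tfrac12\ell^{3/2-\kappa}\quad\Longrightarrow\quad\mathrm{Var}(Y_{k+1}\mid\text{past})\ge\rho^2\ell^{1-\kappa-2\eta}. \tag{4}$$

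Let $E$ be the set of columns where the gap exceeds $\rho^{1/2+40\varepsilon}$. The other columns contribute $o(Y_k)$, and the gap is at most $3L^{1/2+\varepsilon}$. Hence $|E|\ge\ell^{1-\kappa-\eta}$.

Up to probability $O(\rho^{-A/2})$, the next height at $x$ is a function of the clocks in a rectangle of half-width $\lambda_\rho+1$ and half-height $\rho^{1/2+35\varepsilon}$ around the current interface. Horizontally this is (L). Vertically, resample the clocks above and below the rectangle. By (R), both trajectories equal their backgrounds near the resampled region. These backgrounds agree at distance $C\mu$ from it, so no disagreement escapes.

For $x\in E$, the rectangle of $h^u(x)$ is disjoint from that of every $h^v(y)$. Put $Z=\sum_{x\in E}h^u_{k+1}(x)$. Then (V) and (R) give
$$\mathrm{Cov}(Y_{k+1},Z)=|E|\rho^2(s_\rho+o(1)),\qquad\mathrm{Var}\,Z\lesssim|E|\rho^{2+2\varepsilon}.$$
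The Cauchy–Schwarz inequality yields (4).

Stop $Y$ when it reaches $L^{3/2-3\kappa/4}$, which has probability $\lesssim L^{-\kappa/4}$. By optional stopping and (4), the expected time spent above $\frac12\ell^{3/2-\kappa}$ before then is at most $L^{2-0.4\kappa}$.

Except with probability $\lesssim L^{-\kappa/4}$, there are therefore two stopping times before $L^2-\ell^2$, at least $\ell^2$ apart, at which $Y$ is below this level. At each of them, (C) on $\lesssim b$ intervals gives complete coalescence with conditional failure probability $\lesssim b\ell^{-\kappa/10}$. The total failure probability is $\lesssim L^{-\kappa/4}+b^2\ell^{-\kappa/5}$, which is below $L^{-\kappa/10}$.

### E. Thinning: statement (T)

We find one thin piece of interface and extend it sideways. All steps last $\ell^2$. Put $w=\ell^{1/12}$, $\nu=40\Lambda/n$, $u_0=u$ and $v_0=v$.

In the first step run $\langle u\rangle$ and $\langle v\rangle$, obtaining heights $u_1$ and $v_1$. By (C) they agree on a given interval of length $10\lambda$ in $[-\Lambda/2,\Lambda/2]$ with probability at least $1/2$. There are at least $cb$ such intervals that are independent up to the error in (L). So they agree on one of them, $I_1$, with centre $x_*$.

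After step $k$ we shall have functions $v_k\le u_k$, equal on an interval $I_k$, with the true state between $v_k-w$ and $u_k+w$. We maintain two properties:

1. $u_k$ and $v_k$ are within $\ell^{1/13}$ of $F_\ell$.
2. $u_k-v_k\lesssim\ell^{1/2+\varepsilon}$ within distance $30\lambda$ of $I_k$.

*The step.* After restarting, define an upper configuration equal to the true one on $I_k$ and to $\langle u_k+2w\rangle$ elsewhere. Define a lower one in the same way. Both are admissible. Their heights after the step satisfy $v'\le h\le u'$. By (L), all three trajectories agree on $I_k$ shortened by $\lambda$.

Apply (T) at scale $\ell$ at the two points lying a distance $\lambda$ inside the ends of $I_k$. Properties 1 and 2 permit this. If both applications succeed, let $I_{k+1}$ be $I_k$ lengthened by $\nu$ at each end. Take a cutoff $\chi$ equal to one on $I_{k+1}$ and falling to zero over a distance $\lambda$, and set
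$$u_{k+1}=u'+\chi(h-u'),\qquad v_{k+1}=v'+\chi(h-v').$$
Otherwise set $u_{k+1}=u'$ and $v_{k+1}=v'$, and shorten $I_k$ by $\lambda$ at each end.

Three failures have probability at most $(2n\ell^{-A/3})^3$. With fewer, $I_k$ contains $I_k^0=\{|x-x_*|\le\lambda+\nu k\}$ and exceeds it by at most $4\lambda$ at each end.

*Property 1.* We have
$$u_k=P^ku+N_k^u+\sum_{i\le k}P^{k-i}J_i . \tag{5}$$
Here $N^u$ is the propagated sum of the increments $u'-Pu_{i-1}$, and $J_i=\chi(h-u')\le0$. Lemma 1 applies to $N^u$ with $a\lesssim\ell^\varepsilon$.

Each $J_i$ has $\|J_i\|_\ell\lesssim\ell^{3\varepsilon}$ and support of length $O(\lambda)$. Hence $P^jJ_i$ has slope $\lesssim\ell^{3\varepsilon-1/2}/j$ for $j\ge1$. Summing over $j$ costs a logarithm, and the smoothing rule gives property 1. The same holds for $v_k$, whose corrections are nonnegative.

*Property 2.* Put $g=u-v$ and $W=N^u-N^v$, so that $(g-W)_{k+1}\le P(g-W)_k$. Let $S_j$ be the Gaussian walk with kernel $P$, started at a point $x$ within $30\lambda$ of $I_k$. Let $T$ be the first $j$ with $S_j\in I^0_{k-j}$, or $k$ if there is none earlier. Then
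$$g_k(x)\le\mathbb E_S\big[W_k(x)-W_{k-T}(S_T)\big]+\mathbb E_S\big[g_0(S_k);T=k\big]. \tag{6}$$

A Gaussian walk with unit variance and drift $\delta\ge0$, started at height $a$, stays positive for $j$ steps with probability at most $C(1+a)(j^{-1/2}+\delta)$. Here $a\lesssim1$ and $\delta\lesssim\nu/\ell\lesssim1/b$, and a jump across $I^0$ has negligible probability. Thus $\mathbb P(T\ge j)\lesssim j^{-1/2}$ for $j\le n$.

By Lemma 1, applied to all partial sums, the first term of (6) is $\lesssim\ell^{1/2+\varepsilon}\,\mathbb ET^{1/4}\lesssim\ell^{1/2+\varepsilon}$. If $k\le b^{3/2}$, then w.o.p. $|S_k|\le\Lambda$, and the second term is $\lesssim L^{1/2-2\kappa}$. Otherwise it is $\lesssim b^{-3/4}L^\alpha$. Both bounds are below $\ell^{1/2}$, which proves property 2.

*Conclusion of the argument.* After step $n/2$, the interval $I_k$ contains $[-19\Lambda,19\Lambda]$. Later corrections are therefore negligible on $[-10\Lambda,10\Lambda]$.

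The signs of the corrections and $v_k\le u_k$ give
$$P^kv+N_k^v\le u_k\le P^ku+N_k^u .$$
So at $k=\lceil n/2\rceil$ we have $|u_k-P^ku|\lesssim L^{1/2+2\varepsilon}$ on $[-15\Lambda,15\Lambda]$. The remaining steps smooth this difference on scale $L$ and add a term of norm $\lesssim\ell^\varepsilon$. Since $h=u_n$ on $I_n$, we obtain $\|h-P^nu\|_L\le L^{3\varepsilon}$ on $[-10\Lambda,10\Lambda]$.

The excluded events have total probability $O(L^5\ell^{-A/2})$, which is below $L^{-A/3}$.

### F. Renormalization of the mean and variance

Adding the errors of $n$ steps would not reproduce (M). We show that their main part is a change of the diffusion constant.

For $g\in F_\ell$, let $\Phi_1(g)$ and $\Phi_2(g)$ be the signed errors in (M) and (V) at $x=0$, divided by $\ell^{2/5}$ and $\ell^{-1/20}$ respectively. Thus $|\Phi_i|\le1$. By monotonicity, (L) and (R), they change by at most $\ell^{-1/4}$ if $g$ is changed by a constant, by $O(\ell^{1/10})$, or outside $[-5\lambda,5\lambda]$. To this accuracy we may evaluate them on heights and translate them to any column.

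Let $\mathcal Rg(x)=-g(-x)$. Spin reversal combined with the rotation by $\pi$ is a symmetry of (1). It maps $\langle g\rangle$ to $\langle\mathcal Rg\rangle$, up to rounding, and exchanges the top and bottom of the interface. These differ by $O(\ell^{1/12})$, so
$$\Phi_1(\mathcal Rg)=-\Phi_1(g)+O(\ell^{-1/4}). \tag{7}$$

Start from $\langle f\rangle$ with $f\in F_L$, and let $h_k$ be the height at time $k\ell^2$.

*Step 1: smooth observables.* For $g\in F_L^{\eta/4}$, let $\bar\Phi_i(g)$ be the mean of $\Phi_i$ one step after starting from $\langle g\rangle$. Let $d(g,g')$ be the sup distance modulo constants, on a symmetric grid of mesh $\ell^{1-6\kappa}$ in $[-10\lambda,10\lambda]$.

If $d(g,g')\le\ell^{1/2-2\kappa}$, then (C) shows that admissible states with these profiles, after a vertical translation, coalesce on $[-6\lambda,6\lambda]$ with failure probability $O(\ell^{-\kappa/10})$. Hence
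$$\min\Big\{1,\ \inf_g\big[\bar\Phi_i(g)+2\ell^{2\kappa-1/2}d(\cdot,g)\big]\Big\}$$
approximates $\bar\Phi_i$ within $O(\ell^{-\kappa/10})$.

Mollify this function at width $\ell^{1/2-3\kappa}$ in each grid variable. The result $\Psi_i$ is bounded by one and invariant under adding constants. With heights measured in units of $\sqrt\ell$, the absolute values of its partial derivatives up to order three sum to at most $\ell^{30\kappa}$. By (7) and the same symmetry, we may antisymmetrize $\Psi_1$ under $\mathcal R$. We have
$$\mathbb E\Phi_i(h_k)=\mathbb E\Psi_i(h_{k-1})+O(\ell^{-\kappa/10}).$$

*Step 2: Gaussian replacement.* Take $\rho\approx\ell^{1-1/200}$. Let $X_t$ solve
$$\partial_tX=D_\ell\,\partial_x^2X+\sqrt{s_\rho}\,\dot B,\qquad X_0=0,$$
where $\dot B$ is space-time white noise.

Expand $h_t-P_tf$ in increments of duration $\rho^2$. In units of $\sqrt\ell$, their conditional means and the change of diffusion constant contribute at most $\ell^{-1/30}$. Each centred increment is at most $\ell^{-1/400+\eta}$, and the total variance is $\lesssim b\ell^{2\varepsilon}$.

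Consider the conditional covariance at $x,x'$ of an increment followed by $j\ge1$ further steps. By (L), we may replace $p_j(x'-y')$ by $p_j(x'-y)$ in the double sum over $y,y'$. Then (V) shows that it differs from the corresponding covariance for $X$ by
$$\lesssim\rho^{1-1/20}j^{-1/2}+\rho^{1+2\varepsilon}j^{-1}.$$
The sum of these errors, divided by $\ell$, is at most $\ell^{-1/300}$.

Replace the increments by the Gaussian ones, one at a time from the last, and expand $\Psi_i$ to second order (Lindeberg's method). The preceding bounds give
$$\mathbb E\Psi_i(h_t)=\mathbb E\Psi_i(P_tf+X_t)+O(\ell^{-1/500}). \tag{8}$$

*Step 3: Gaussian computation.* From now on measure length, time and height in units of $\ell$, $\ell^2$ and $\sqrt\ell$. The grid then has length $\lesssim1$. For $t\ge1$ put $G_t(g)=\mathbb E\Psi_1(g+X_t)$.

A smooth $\varphi$ can be added to $X_t$ on the grid by adding the forcing $(\partial_u-D_\ell\partial_x^2)[(u-t+1)\chi\varphi]$ during $u\in[t-1,t]$, where $\chi$ is a cutoff. By the Cameron–Martin formula, the first two derivatives of $G_t$ are therefore $\lesssim1$ in the local $C^2$ norm modulo constants.

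The law of $X_t$ is invariant under $\mathcal R$, and $\mathcal R$ fixes linear functions. So $G_t$ *vanishes on every affine function*. Expanding around the tangent of $g$ at zero gives
$$|G_t(g)-a_tg''(0)|\lesssim\|g'''\|_\infty+\|g''\|_\infty\big(\|g'\|_\infty+\|g''\|_\infty\big),\qquad a_t=DG_t(0)[x^2/2].$$

For $t'>t$, the field $X_{t'}$ has the law of $X_t$ plus an independent smooth field. The local $C^2$ norm of that field, modulo constants, has mean $\lesssim t^{-1/4}$. Hence $|a_t-a_n|\lesssim t^{-1/4}$.

We also have $|\partial_x^jP^kf|\le CL^{30\varepsilon}k^{1/4-j/2}$ for $j=1,2,3$. Consequently, for $2\le k\le n$,
$$\mathbb E\Phi_1(h_k(x+\cdot))=a_n(P^{k-1}f)''(x)+O(L^{61\varepsilon}/k), \tag{9}$$
$$\mathbb E\Phi_2(h_k(x+\cdot))=c_n+O(L^{31\varepsilon}k^{-1/4}),\qquad c_n=\mathbb E\Psi_2(X_n). \tag{10}$$
Equation (10) uses only the bound on the first derivative.

Propagate the errors (9) to time $n$ and add them:
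$$\mathbb Eh_n=P^nf+\ell^{-1/10}a_n\,n\,(P^nf)''+O(\ell^{-1/10}L^{62\varepsilon}).$$
Set $D_L=D_\ell+\ell^{-1/10}a_n$. Within the same error, the first two terms equal $\exp(nD_L\partial_x^2)f$. In these units, (M) at scale $L$ allows the error $\ell^{-1/10}b^{2/5}$, which is larger. This proves (M).

Orthogonality of martingale increments shows that the normalized covariance sum in (V) at scale $L$ equals
$$\frac1n\sum_{k<n}P^{n-1-k}\big[s_\ell+\ell^{-1/20}\mathbb E\Phi_2(h_k)\big]+O(\ell^{-1/10+3\eta}),$$
where the last term comes from the conditional means. Set $s_L=s_\ell+\ell^{-1/20}c_n$. By (10) the error is $\lesssim\ell^{-1/20}L^{31\varepsilon}b^{-1/2}$, which is below $L^{-1/20}$. This proves (V) and completes Proposition 1. ∎

### G. The noiseless dynamics

Let $q=0$. Statement (B) is then trivial.

Call a non-constant configuration a *staircase* if every lower neighbour of a minus site is minus. For example, $\langle f\rangle$ is a staircase when $f\in F_\ell$. On both lattices each site has as many lower as upper neighbours. A spin of a staircase can therefore flip only if all its lower neighbours are minus and all its upper neighbours are plus. It then flips at rate $1/2$, and the result is a staircase.

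On the triangular lattice $H=h+1$ has steps $\pm1$. We call every column *main* and *open*.

On the Kagomé lattice the main columns are the even ones. Put $H=h+2$ on them and $H=h+1$ on the others. Consecutive main heights differ by $\pm2$. Each odd column has the height of its left or its right neighbour, and we call this choice its *gate*. A main column is open if both adjacent gates point away from it.

The flip rule now reads as follows.

- Each gate is reset to a uniform value at rate one.
- At an open main column, the two adjacent steps are exchanged at rate $1/2$. This leaves the gates unchanged.

In law, therefore, the gates evolve autonomously and the steps are stirred through the open columns.

**Lemma 3.** *Let $t\le\ell^2$.*

*(a) $\mathbb EH_t(x)=\mathbb EH_0(x+S_t)+O(1)$. The variable $S_t$ does not depend on $H_0$. It can be coupled w.o.p. within $\lesssim(1+t)^{1/4}$ of a centred Gaussian of variance $2D_*t$, with $D_*>0$.*

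*(b) Let two staircases differ at one site, in column $y$, and put $w_t(x)=\mathbb E|H_t(x)-H_t'(x)|$. Then $w_t(x)\lesssim(1+t)^{-1/2}$, and $w_t(x)$ is smaller than every negative power of $\ell$ for $|x-y|\ge(1+t)^{1/2}\log^{5/2}\ell$. If $y$ is main, then $\sum_xw_t(x)\ge c>0$.*

*Proof.* Given the history of the gates, the mean of $H$ solves a linear heat equation. Its backward walk $S$ inspects its column at rate one and, if the column is open, jumps to a uniformly chosen adjacent main column. Making the initial gates independent and uniform changes $H_0$ by $O(1)$.

Call a gate *known* if the walk has inspected it since its last reset. The number of known gates increases by at most two at rate one, and each is forgotten at rate one. Its return times to zero have exponential tails, and it is zero at any given time with probability at least $c$. Whenever it is zero, the gates are uniform and independent of the past of the walk.

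The increments of $S$ between these returns are thus independent, identically distributed, symmetric and non-degenerate. Skorokhod embedding gives (a). Conditioning on the return times and on the absolute values of the increments, the Littlewood–Offord inequality gives $\mathbb P(S_t=x)\lesssim(1+t)^{-1/2}$.

In (b) the staircases are ordered, so $w_t$ is a difference of means and may be computed with common gate resets. By time $\log^2\ell$ all gates have w.o.p. been reset, and the staircases differ at $\lesssim1$ sites. The upper bounds follow from the last estimate and the tails of the martingale $S$.

For the lower bound, $w_t(x)$ is a constant times the probability that the walk from $x$ ends at $y$, given the initial gates. Restrict to the event that no gate is then known. This removes the conditioning, and the sum over $x$ is at least $c$. ∎

*Fluctuations and (M).* Statement (M) follows from (a), with error $\lesssim\ell^{\alpha/2}$. By (b), the martingale $u\mapsto\mathbb E(H_t(x)\mid H_u)$ has jumps $\lesssim1$ and variance $\lesssim(1+t-s)^{1/2}$ on $[s,t]$. Hence w.o.p.
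$$|H_t-P_{t-s}H_s|\lesssim(1+t-s)^{1/4}. \tag{11}$$

Decompose $H_t-P_tH_0$ into terms $P_{\rho^2}(H_{t-\rho^2}-P_{3\rho^2}H_{t-4\rho^2})$ with dyadic $\rho$, truncating the last at time zero. Each has size $\lesssim\rho^{1/2}$ and slope $\lesssim\rho^{-1/2}$. Thus
$$|(H_t-P_tH_0)(x)-(H_t-P_tH_0)(x')|\lesssim|x-x'|^{1/2}. \tag{12}$$
In particular, for profiles in $F_\ell^\theta$, all straight runs have length $\lesssim1$.

*Locality for staircases.* Change the initial state outside $I$ one site at a time. Replace the outside clocks by independent ones in chronological order, so that each replacement changes at most one spin. There are polynomially many changes. By (b), w.o.p. none has an effect at distance $\lambda/2$.

*Statement (V).* Take uniform initial gates. Under stirring, heights are affine functions of the initial steps. The normalized covariance sum $V$ in (V) is therefore a polynomial of degree two in these steps. By (11), $|V|\lesssim1$ for every staircase.

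Smooth $f$ over length $\ell^{1/2}$. This changes it by at most $\ell^{0.3}$ and gives a slope $m$ with $|m|\le\ell^{-1/5}$. Choose consecutive pairs of steps independently. With probability $\theta|m|$ both have the sign of $m$, and otherwise they are (up, down).

The mean of $V$ is a quadratic polynomial in $\theta$, bounded by $\lesssim1$ on $[0,\ell^{1/5}]$. Its values at $0$ and $1$ therefore differ by $\lesssim\ell^{-1/5}$. At $\theta=1$ the staircase is w.o.p. within $\lesssim\ell^{2/5}$ of $f$ on $[-5\lambda,5\lambda]$. By monotonicity and locality, this difference changes $V$ by $\lesssim\ell^{-1/10}$. So $V$ is independent of $f$ to that accuracy.

To identify its value, average over independent uniform steps, which w.o.p. give an admissible staircase. Only the diagonal terms of the polynomial survive. They sum to a constant times $\ell^{-2}$ times the mean square displacement of one stirred step. Taking differences in the mean equation shows that this displacement has the law of $S_{\ell^2}$. This gives (V) with $s_*>0$.

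*Statement (C).* Localize as in Part D. The staircases then differ only on $[-4\lambda,4\lambda]$, and their gap is $\lesssim\ell^{1/2}$.

Let $Y_t$ be the conditional expectation of the area between them at time $\ell^2$. It is a nonnegative martingale, and it bounds the conditional probability of not coalescing. By (b), its jumps are $\lesssim1$ and it is $\lesssim$ the current area. Call a flip *effective* if it occurs in a main column of just one staircase. Such a flip changes $Y$ by at least $c$.

Start from a value $y\ge1/\ell$, and stop at the time $\tau$ when $Y$ reaches $y^+=\max(1,y\ell^{\kappa/4})$. Divide time into windows of length $\log^2\ell$. In a window, let $Q$ count the effective flips before $\tau$. Let $\Delta\le Cy^+$ count the main columns that disagree at its beginning, and let $\delta$ be the probability that $\tau$ falls in it.

Every maximal interval of disagreement contains a corner of one staircase, and straight runs are short. Each such corner produces an effective flip within unit time with probability at least $c$. Hence $\Delta\lesssim\mathbb EQ+y^+\delta$.

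All gates are w.o.p. reset during the window. At its end, every disagreeing column is therefore equal or adjacent to a main column that disagreed within the window. The area is then $\lesssim\ell^{1/2}(\Delta+Q)$. So at the beginning of the window
$$Y\lesssim\ell^{1/2}\big(\mathbb EQ+y^+\delta\big).$$

Optional stopping gives $\sum\mathbb EQ\lesssim yy^+$ and $y^+\sum\mathbb E\delta\le y$. The expected total duration of the windows before $\tau$ that begin with $Y\ge y\ell^{-\kappa/4}$ is thus $\lesssim\ell^{1/2+\kappa/4}y^+\lesssim\ell^{2-\kappa/2}$. Hence $Y$ drops by the factor $\ell^{\kappa/4}$ within time $\ell^{2-\kappa/4}$, except with probability $\lesssim\ell^{-\kappa/4}$. After $O(1/\kappa)$ repetitions $Y\le1/\ell$, which proves (C).

*Statement (T).* Put $\rho=\ell^{1-\kappa}$. Apply (C) at scale $\rho$ in many distant intervals of $[-\lambda,\lambda]$, and use locality. W.o.p. the trajectories from $\langle u\rangle$ and $\langle v\rangle$ then agree throughout $[\rho^2,2\rho^2]$ on an interval of length $\lambda_\rho$, centred at some $x_*$.

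During this time we tighten the two bounds. A *bubble* is a main column in $[-30\lambda,30\lambda]$ where they differ at a single site, while both adjacent columns agree. The true spin at that site equals the spin of one bound. We flip the spin of the other bound, which remains a staircase and a bound. We do this for the first bubble in each period of length $\ell^{1/10}$.

By (b), these corrections add only $\lesssim(t-s)^{1/2}\ell^{-1/10}$ to (11), and $\lesssim|x-x'|\ell^{-1/10}$ to (12). Straight runs therefore remain of length $\lesssim1$.

Consider the expected area between the bounds on $[-40\lambda,40\lambda]$ at time $2\rho^2$, computed from the current state without further corrections. It is nonnegative and initially $\lesssim\ell^{1+\alpha}$. Its martingale part is $\lesssim\ell^{3/2}$, and each correction lowers it by at least $c$. Hence there are $\lesssim\ell^{1+\alpha}$ corrections, far fewer than the $\rho^2\ell^{-1/10}$ periods. Some period contains no bubble.

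We claim that if a main column in $[-20\lambda,20\lambda]$ disagrees, then a bubble appears within time $\lesssim1$ with probability at least $c$.

Take the disagreement nearest to $x_*$, say on the right. Write $\uparrow$ and $\downarrow$ for steps common to the two bounds, and $\lhd$ and $\rhd$ for steps at which the gap opens or closes. A bounded number of prescribed rings turns any of the patterns
$$\lhd\rhd,\qquad\downarrow\uparrow\lhd,\qquad\uparrow\downarrow\lhd$$
into a bubble, when the gap is zero at their left end. For example,
$$\downarrow\uparrow\lhd\ \to\ \downarrow\lhd\uparrow\ \to\ \lhd\downarrow\uparrow\ \to\ \lhd\rhd\lhd,$$
and in $\lhd\rhd$ it remains only to set two gates.

By symmetry, suppose that the first $\lhd$ is preceded by $\uparrow$. Until one of the patterns appears, it moves only by $\uparrow\lhd\leftrightarrow\lhd\uparrow$. It thus stays attached to one down-step of the lower bound, and this step stays at distance greater than two from the preceding down-step.

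Suppose this lasts for a time $t$. In the stirring description, the down-steps on either side of the separation then move as if those on the other side were absent. Each family has density $\gtrsim1$. Apply (11) to each family alone, with $t$ a large enough power of $\log\ell$. W.o.p. each then extends a distance $\sqrt t$ beyond the initial end of the other. This contradicts their separation and proves the claim.

It follows that w.o.p. all main columns in $[-20\lambda,20\lambda]$ agree at some time in the period without a bubble. The true state is then a staircase there. Give both bounds its gates on that interval. By locality the true state remains a staircase on $[-15\lambda,15\lambda]$ until time $\ell^2$.

At time $2\rho^2$ it lies between the uncorrected bounds. So (11), (12) and smoothing over the remaining time give $\|h-Pu\|_\ell\lesssim\ell^{2\varepsilon}$ on $[-10\lambda,10\lambda]$. Thus (T) holds w.o.p.

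*Statements (R) and (L).* Apply the last argument at scale $\ell^{0.22}$ throughout the box. An $\ell$-admissible state w.o.p. becomes a staircase before time $\ell^{1/2}$, with fluctuation norm $\lesssim\ell^{0.66\varepsilon}$. Now (R) follows from (11) and (12), and (L) from finite speed and locality for staircases. This proves Proposition 2. ∎

### H. Proof of the Theorem

Choose $\ell_0$ large. By finite speed, the statements at scales in $[\ell_0,\ell_0^{100}]$ depend on a finite space-time region, up to an arbitrarily small error. As $q\to0$, the probability that any mark in this region acts differently than at $q=0$ tends to zero, uniformly in the initial state. Proposition 2 therefore gives these statements for all $q<q_0$.

Proposition 1 extends them to all scales. The changes of $D_\ell$ and $s_\ell$ are summable and small, so its assumptions persist, and $D_\ell\to D>0$ and $s_\ell\to s>0$.

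Part (a) follows from (2), (B) and dominated convergence.

By (3), $\omega$ decays faster than any power. A stationary spin differs from the spin obtained by starting from all plus a time $t$ earlier with probability at most $\sum_{j\ge t}\omega(j)$. By finite speed, the latter spins are independent at distances above $Ct$, up to an exponentially small error. This gives (b).

The proof of (8) applies to any smooth test function of $h_t(0)$ with $\ell^2\le t\le L^2$. It gives (c), with limiting variance $s/\sqrt{2\pi D}$, the Edwards–Wilkinson value [19].

Finally, since $z$ is even, changing one neighbour changes the probability of an update to $+$ by at most $(1-2q)/2$. The density of disagreement between $\pi^+$ and $\pi^-$ is therefore at most $\exp\{-[1-z(1-2q)/2]t\}$. It tends to zero for $q>1/2-1/z$. ∎

Table I compares the Theorem with the simulations.

**Table I.** Critical noise of the MVM.

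| Lattice | Simulation [4] | Simulation [6] | Proved here |
|---|---|---|---|
| $(3^6)$ | 0.114(5) | 0.10910(3) | $0<q_c\le1/3$ |
| $(3,6,3,6)$ | 0.078(2) | 0.06192(3) | $0<q_c\le1/4$ |
| $(6^3)$ | 0.089(5) | 0.06400(3) | not covered |

## IV. Conclusion

We have proved that the MVM on the triangular and Kagomé lattices has an ordered phase, and hence a phase transition at positive noise. The ordered states have rapidly decaying correlations, and their interface has Edwards–Wilkinson fluctuations.

At positive noise the proof uses rule (1) only through monotonicity, up-down symmetry, the lattice symmetries and closeness to the noiseless rule. It therefore gives two ordered states for every sufficiently small nearest-neighbour perturbation with these properties, reversible or not. This confirms the picture of Grinstein *et al.* [2] at low noise.

The constant $q_0$ is not explicit, and nothing is proved about the exponents at $q_c$. The magnetization is that of the infinite lattice started from an ordered state; we do not treat the stationary average on finite tori. The honeycomb lattice remains open. It has no ties, so its noiseless dynamics freezes and provides no analogue of Proposition 2.
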